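\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}
\title[Semistability and Uniqueness of End-Sum]{Semistability of Subgroups of Mapping Class Groups and Uniqueness of End-Sum}
\author{Claude}
\date{Autonomous unpublished manuscript}
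\keywords{End-sum, semistability at infinity, Mittag-Leffler end, mapping class group, hyperfinite equivalence relation.}

\begin{abstract}
We prove that every finitely presented subgroup of a mapping class group is semistable at infinity. Hence $H^2(G;\Z G)$ is free abelian for every such group $G$, and in dimensions at least four, end-sums of universal covers of closed manifolds with such fundamental groups depend only on the chosen ends. The proof converts a failure of semistability into an invariant measure on area minimizing cuts of the Cayley graph, and then establishes an analogue of Stallings' ends theorem for such measures. An appendix supplies the required material on measure preserving actions.
\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the following theorem, which confirms the semistability conjecture for a large class of groups.

\begin{maintheorem}
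Every finitely presented subgroup of the mapping class group of an orientable surface of finite type is semistable at infinity.
\end{maintheorem}

Our motivation is the uniqueness problem for end-sum. Two open $n$-manifolds are end-summed by removing a regular neighborhood of a ray from each and gluing along the resulting copies of $\R^{n-1}$. Calcut, Guilbault, and Haggerty~\cite{cgh} showed that varying the rays can produce uncountably many proper homotopy types, even from one-ended $4$-manifolds. They asked whether the rays can matter when the summands are contractible, or when one summand is an exotic $\R^4$. In the other direction, Calcut and Gompf~\cite{cg} proved that for $n\geq4$ the rays do not matter at \emph{Mittag-Leffler} ends, meaning ends in which any two rays are properly homotopic.

Among the most important open manifolds, and a main source of contractible ones, are the universal covers of closed manifolds. Whether all ends of such a cover are Mittag-Leffler depends only on the fundamental group $G$. When they are, $G$ is called \emph{semistable at infinity}. The conjecture that every finitely presented group has this property goes back to Geoghegan in 1979 (see Guilbault~\cite{guilbault}). It would imply that $H^2(G;\Z G)$ is always free abelian~\cite{gm}, which is also open. We obtain both consequences for our groups.

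\begin{corollary}\label{cor:intro}
Let $G$ be a finitely presented group having a finite index subgroup that embeds in a mapping class group.
\begin{enumerate}[label=(\arabic*)]
\item The group $H^2(G;\Z G)$ is free abelian.
\item Suppose that $G$ is one-ended, and let $M$ be the universal cover of a closed smooth $n$-manifold with fundamental group $G$, where $n\geq4$. Let $M'$ be any open $n$-manifold with a single end, which is Mittag-Leffler, such as another cover of this kind or an exotic $\R^4$. Then, for fixed orientations, the end-sum of $M$ and $M'$ is independent of the rays up to diffeomorphism.
\end{enumerate}
\end{corollary}

Semistability is known for groups with an infinite, finitely generated normal subgroup of infinite index (Mihalik~\cite{mihalik83}), and it is preserved by amalgams and HNN extensions over finitely generated subgroups (Mihalik and Tschantz~\cite{mt}). It is known for hyperbolic groups~\cite{bm,bowditch99,swarup}, for groups hyperbolic relative to polycyclic subgroups (Hruska and Ruane~\cite{hr}), for cocompactly cubulated groups (Shepherd~\cite{shepherd}), and for mapping class groups themselves (see~\cite{mihalik26}). Mihalik's manual~\cite{manual} surveys the subject. These results use the geometry or the normal structure of the group in question, and neither is inherited by subgroups. The groups in the Main Theorem include all finitely presented subgroups of braid groups and of right-angled Artin groups. They need not have finite classifying spaces, and some have unsolvable conjugacy problem (Bridson~\cite{bridson}).

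The proof has two halves. If $G$ is not semistable, then certain covers of a neighborhood of infinity contain arbitrarily large least area cuts. Viewing these cuts from a random point, in the manner of Benjamini and Schramm~\cite{bs}, we obtain an action of $G$ on an infinite measure space and an almost invariant subset of that space. We then show that such a subset forces $G$ to have an abelian subgroup of codimension one. This resembles Stallings' theorem, in which the measure space is $G$ itself.

Several ideas are borrowed. The uncrossing of least area cuts descends from Freedman, Hass, and Scott~\cite{fhs}, and the counting of triangles from Kneser and Dunwoody~\cite{dunwoody}. Commuting subgroups are treated by a spectral gap argument, as in Popa~\cite{popa}. The reduction to a subsurface follows Kida~\cite{kida}. The final induction along a hierarchy of splittings follows the strategy of Hruska and Ruane~\cite{hr}.

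We do not settle the general conjecture. A natural next case is the following.

\begin{question}
Is every finitely presented subgroup of $GL_n(\Z)$ semistable at infinity?
\end{question}

Our method needs two typical cuts to meet in a set that is finite modulo a common abelian stabilizer. We deduce this from the hyperbolicity of curve graphs, and we know of no substitute in higher rank.

The paper is organized as follows. Section~\ref{sec:conv} fixes conventions and lists the facts we quote about mapping class groups. Section~\ref{sec:cuts} constructs an essential cut from a failure of semistability. Section~\ref{sec:least} replaces it by a canonical least cut. Section~\ref{sec:ends} gives a criterion for two walls to be nested, and Section~\ref{sec:pairs} verifies that criterion. Section~\ref{sec:rigid} proves the analogue of Stallings' theorem. Section~\ref{sec:main} deduces the Main Theorem. Appendix~\ref{app} concerns measure preserving actions.

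\section{Conventions, Semistability, and Mapping Class Groups}\label{sec:conv}

\subsection{Conventions}

Cochains have $\Z/2$ coefficients and are identified with their supports. Thus $+$ denotes symmetric difference, and the coboundary $\delta A$ of a vertex set $A$ is the set of edges with exactly one endpoint in $A$. Two subsets $A$ and $A'$ of a set are \emph{nested} if one of the four intersections formed from them and their complements is empty. If a group $C$ acts on a set, a subset is \emph{$C$-finite} if it lies in finitely many orbits. Measure spaces are standard and $\sigma$-finite. Their subsets and maps are measurable, and null sets are ignored.

For a torsion-free, finitely presented group $G$, we fix a locally finite, simply connected, simplicial $2$-complex $X$ with vertex set $G$ on which $G$ acts by left multiplication. The $2$-skeleton of a large Rips complex will do. The action on cells is free. Let $S$ be the set of neighbors of $1$, and let $|g|$ be the word length with respect to $S$. Every $1$-cocycle of $X$ has the form $\delta A$. We call $A$ and $G-A$ its two \emph{sides}.

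\subsection{Semistability}\label{ssec:ss}

Suppose that $X$ is one-ended. Consider sequences $V_0\supset V_1\supset\cdots$ of connected full subcomplexes with finite complements and empty intersection. Using a base ray, let $\Lambda_j$ be the image of $\pi_1(V_j)$ in $\pi_1(V_0)$. Then $G$ is semistable at infinity if and only if the groups $\Lambda_j$ are eventually constant for every such sequence. For any finitely presented group, semistability is unaffected by passing to a finite index subgroup. See Geoghegan~\cite[Ch.~16]{geoghegan}.

\subsection{Mapping class groups}\label{ssec:mcg}

Let $\Sigma$ be a closed oriented surface with finitely many punctures and negative Euler characteristic. A \emph{curve} is an isotopy class of essential, nonperipheral, simple closed curves. The \emph{pieces} of a possibly empty multicurve $\sigma$ are the components of $\Sigma-\sigma$ other than thrice punctured spheres. Let $\Gamma$ be the kernel of the action of $\Mod(\Sigma)$ on $H_1(\Sigma;\Z/3)$. We use the following facts.

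\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} The group $\Gamma$ is torsion-free. A subgroup $H\leq\Gamma$ that preserves a finite set of curves fixes each of them. If $H$ preserves a multicurve, then it preserves each piece $Y$, its image $H_Y\leq\Mod(Y)$ is torsion-free, and the kernel of $H\to\prod_Y H_Y$ is abelian. If $H_Y$ is abelian and fixes no curve of $Y$, then it is generated by a pseudo-Anosov class (Ivanov~\cite{ivanov}).
\item\label{M2} Every subgroup of $\Gamma$ is free abelian of finite rank or contains a free group of rank two~\cite{blm,ivanov}. There is a number $n_0$ such that, whenever $a,b\in\Gamma$ do not commute, two words of length at most $n_0$ in $a$ and $b$ generate a free group of rank two (Mangahas~\cite[Thm.~1.1]{mangahas}).
\item\label{M3} For each piece $Y$, the curve graph $\cC(Y)$ is hyperbolic, pseudo-Anosov classes act on it loxodromically~\cite{mm}, and $\Mod(Y)$ acts acylindrically~\cite{bowditch08}. Any two points of $\cC(Y)\cup\partial\cC(Y)$ are joined by a geodesic~\cite[Lemma~5.14]{minsky}. (For the two smallest types of piece, these are standard facts about the Farey graph.) There is an equivariant Borel map assigning to each point of the sphere $\PML(Y)$ of projective measured laminations either a point of $\partial\cC(Y)$ or a nonempty multicurve of $Y$~\cite{klarreich,kida}.
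\item\label{M4} The group $\Mod(\Sigma)$ acts amenably on a compact metrizable space $Q_0$ (Hamenst\"adt~\cite{hamenstadt}, Kida~\cite{kida}). So, for each subgroup $G$, there are continuous maps $m_n\colon Q_0\to\Prob(G)$ with $\sup_q\|m_n(gq)-gm_n(q)\|_1\to0$ for every $g\in G$.
\end{enumerate}

By~\ref{M2}, solvable subgroups of $\Gamma$ are abelian, ascending chains of abelian subgroups stabilize, and an abelian subgroup of a nonabelian subgroup has infinite index in it. Define
\[
Q=Q_0\times\prod_Y\PML(Y),
\]
where $Y$ runs over all pieces of all multicurves. This is a compact metrizable space on which $\Gamma$ acts by homeomorphisms.

Until Section~\ref{sec:main}, $G$ is a finitely presented subgroup of $\Gamma$. Call $G$ \emph{rigid} if it is nonabelian and $C\bs X$ is one-ended for every abelian subgroup $C$. In particular, a rigid group is one-ended and does not split over an abelian subgroup.

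\begin{lemma}\label{lem:bound}
Let $G$ be rigid and let $C\leq G$ be abelian. Then every $C$-invariant, $C$-finite cocycle has a side that is $C$-invariant and $C$-finite.
\end{lemma}

\begin{proof}
A subgroup $C'$ of index at most two preserves each side. As $C'\bs X$ is one-ended, exactly one side is $C'$-finite. So $C$ preserves that side.
\end{proof}

\section{Essential Cuts}\label{sec:cuts}

By a \emph{$G$-space} we mean a nonzero measure space $(\Omega,\mu)$ with a free, ergodic, measure preserving action of $G$, together with an equivariant map $\Omega\to Q$. Its orbit relation is hyperfinite by~\ref{M4} and Fact~\ref{fact:cfw}. For $\cE\subseteq\Omega$, put
\[
E_\omega=\{x\in G \mid \omega\in x\cE\}.
\]
Then $E_{g\omega}=gE_\omega$, and every equivariant family of subsets of $G$ arises in this way. A \emph{cut} is a set $\cA\subseteq\Omega$ such that $\mu(\cA+g\cA)<\infty$ for all $g\in G$. It is \emph{essential} if both $\cA$ and $\Omega-\cA$ have infinite measure. Its \emph{walls} are the cocycles $W_\omega=\delta A_\omega$.

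\begin{lemma}\label{lem:gap}
Let $\kappa=1/n_0$. If $a,b\in G$ do not commute and $\mu(\cE)<\infty$, then
\[
\max\{\mu(\cE+a\cE),\,\mu(\cE+b\cE)\}\geq\kappa\mu(\cE).
\]
In particular, a subgroup of $G$ that fixes a nonzero vector of $L^2(\Omega)$ is abelian.
\end{lemma}

\begin{proof}
Let $u$ and $v$ be the words given by~\ref{M2}. Join each $\omega\in\cE$ to those of $u\omega$ and $v\omega$ that lie in $\cE$. This graph is a forest, so each class of a finite subrelation spans fewer edges than it has points. Integrating and using hyperfiniteness, we get $\mu(\cE\cap u\cE)+\mu(\cE\cap v\cE)\leq\mu(\cE)$. So $\mu(\cE+u\cE)$ or $\mu(\cE+v\cE)$ is at least $\mu(\cE)$, and the triangle inequality gives the first claim. Apply it to level sets to get the second.
\end{proof}

Call a cocycle $W$ \emph{taut} if $|W\cap\delta F|\leq\frac23|\delta F|$ for every finite vertex set $F$. A cocycle contained in a taut cocycle is taut.

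\begin{lemma}\label{lem:taut}
If $\mu(\cE)<\infty$ and almost every $\delta E_\omega$ is taut, then almost every $\delta E_\omega$ is empty.
\end{lemma}

\begin{proof}
Exhaust the orbit relation on $\cE$ by finite subrelations. The $n$th of these partitions the sets $E_\omega$ equivariantly into finite classes. For $\omega\in\cE$, let $a(\omega)$ count the edges at $1$ that lie in $\delta E_\omega$, and let $b_n(\omega)$ count the edges from $1$ to other classes. Tautness says that the sum of $a$ over any class is at most twice the sum of $b_n$. Hence $\int_\cE a\leq2\int_\cE b_n$, and the right side tends to $0$.
\end{proof}

\begin{proposition}\label{prop:cut}
If $G$ is one-ended and is not semistable at infinity, then some $G$-space contains an essential cut.
\end{proposition}

\begin{proof}
Choose $V_j$ as in Section~\ref{ssec:ss} so that the groups $\Lambda_j$ are not eventually constant. Let $p\colon U_j\to V_0$ be the cover corresponding to $\Lambda_j$. The complex $V_j$ has a preferred lift to $U_j$, whose vertex set has finite coboundary. Among all sets that differ from this vertex set by finitely many vertices, choose $P_j$ with $|\delta P_j|$ least.

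We may assume that $p$ is injective on $P_j$. To arrange this, delete every vertex of $P_j$ that shares its fiber with another vertex of $P_j$. There are finitely many of these. Lifting an edge $uv$ of $V_0$ identifies the fibers over $u$ and $v$. If $P_j$ meets these fibers in $I_u$ and $I_v$, then $|I_u+I_v|$ edges of $\delta P_j$ lie over $uv$. The deletion replaces each set that is not a singleton by the empty set, which does not increase $|I_u+I_v|$. It follows from injectivity that $p$ is at most two-to-one on $\delta P_j$.

For a vertex $x$ of $V_0$, let $B_x$ be the largest ball of $X$ about $x$ (taken as a full subcomplex) that lies in $V_0$ and whose loops are null-homotopic in $V_0$. As $X$ is simply connected and cocompact, the radius of $B_x$ tends to infinity with $x$. For each vertex $y$ of $U_j$, the ball $B_{p(y)}$ has a unique lift through $y$.

We claim that $|\delta P_j|$ is unbounded. Suppose that $|\delta P_j|\leq n$ for all $j$. Then each connected component of the union of the edges in $\delta P_j$ has at most $n$ edges. If such a component lies over a sufficiently distant part of $X$, then it projects to a finite cocycle of $X$. By one-endedness, this cocycle is $\delta F$ for a finite set $F$. There are finitely many such cocycles modulo $G$, so $F$ has diameter bounded in terms of $n$. Hence, sufficiently far out, $F$ lifts, and adding its lift to $P_j$ decreases $|\delta P_j|$. This is impossible. So there is an index $i$ such that no edge of any $\delta P_j$ lies over $V_i$. For $j\geq i$, consider the component of $p^{-1}(V_i)$ that contains the preferred lift of $V_j$. All of its vertices lie in $P_j$, and it covers $V_i$ with degree $[\Lambda_i:\Lambda_j]$. By injectivity, $\Lambda_j=\Lambda_i$. This contradiction proves the claim. Pass to a subsequence along which $|\delta P_j|\to\infty$.

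Let $\Omega'$ be the locally compact space of pairs $(W,q)$, where $W$ is a nonempty set of edges of $X$ and $q\in Q$. Fix $q_0\in Q$. For a vertex $y$ of $U_j$, let $W(y)$ be the set of edges of $B_{p(y)}$ whose lifts lie in $\delta P_j$, and put $\omega_y=p(y)^{-1}(W(y),q_0)$. Let $\mu_j$ be the sum of point masses of weight $1/|\delta P_j|$ at the points $\omega_y$ with $W(y)\neq\emptyset$.

Fix an edge $e$ of $X$. Each edge of $\delta P_j$ arises as the lift of $p(y)e$ for at most one $y$. All but boundedly many of the edges of $\delta P_j$ lying over $Ge$ do arise, since $p$ is at most two-to-one on $\delta P_j$. So the compact open set $\{e\in W\}$ has $\mu_j$-measure at most $1$, and the sum of these measures over a set of orbit representatives $e$ tends to $1$. Hence a subsequence of $\mu_j$ converges weakly to a nonzero Radon measure $\mu$.

For the same reason, the vertices $y$ over any fixed finite subset of $X$ contribute $O(1/|\delta P_j|)$ to the measure of any fixed compact set. For $s\in S$ and distant $p(y)$, let $ys$ be the neighbor of $y$ over $p(y)s$. Then $\omega_{ys}$ and $s^{-1}\omega_y$ have the same second coordinate, and their first coordinates agree on a large ball. It follows that $\mu$ is $G$-invariant. Likewise, $\mu$-almost every $W$ is a cocycle, and the minimality of $P_j$ gives $|W\cap\delta F|\leq\frac12|\delta F|$ for all finite $F$.

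Pass to the double cover of $\Omega'$ that records a side $A$ of $W$. Multiply by the Bernoulli shift $[0,1]^G$ to make the action free. The set on which $W$ has an edge at $1$ has finite measure and meets every orbit, so we may pass to an ergodic component in which this remains so. The result is a $G$-space in which $\cA=\{1\in A\}$ is a cut with nonempty taut walls. By Lemma~\ref{lem:taut}, applied to $\cA$ and to its complement, this cut is essential.
\end{proof}

\section{Least Cuts}\label{sec:least}

In Sections~\ref{sec:least}--\ref{sec:pairs}, we assume that $G$ is rigid and that $\cA$ is an essential cut in a $G$-space $\Omega$. These assumptions will lead to a contradiction in Section~\ref{sec:rigid}.

\subsection{A canonical representative}

Choose a positive function $k$ on $G-\{1\}$ such that $k(g^{-1})=k(g)$, $k=1$ on $S$, and $\sum_{g\notin S}k(g)|g|\leq\frac13$. Define the \emph{cost} of a cut by
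\[
\|\cA\|=\frac12\sum_{g\neq1} k(g)\,\mu(\cA+g\cA).
\]
The terms with $g\notin S$ serve only to make the exchange in Lemma~\ref{lem:nest} strict. The \emph{class} of $\cA$ consists of the sets $\cA'$ with $\mu(\cA+\cA')<\infty$. All of them are essential cuts.

\begin{lemma}\label{lem:min}
The cost attains its minimum on the class of $\cA$, and one minimizer contains all of the others.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:gap}, applied to two noncommuting generators, gives $\kappa\mu(\cA+\cA')\leq\|\cA\|+\|\cA'\|$ for each member $\cA'$ of the class. So a monotone limit of members with bounded cost is a member. By Fatou's lemma, its cost is at most the lower limit of their costs. Let $m$ be the infimum of the cost. As $\|\cA'\cup\cA''\|+\|\cA'\cap\cA''\|\leq\|\cA'\|+\|\cA''\|$, the excess of the cost over $m$ is subadditive under unions. Therefore, if $\|\cA_n\|\leq m+2^{-n}$, then $\bigcap_i\bigcup_{n\geq i}\cA_n$ is a minimizer. Countable unions of minimizers are minimizers, and $\mu(\cA'-\cA)+\mu(\cA-\cA')$ is bounded on minimizers. So the difference $\mu(\cA'-\cA)-\mu(\cA-\cA')$ attains its supremum, necessarily at a largest minimizer.
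\end{proof}

From now on, $\cA$ is this largest minimizer. Its walls are nonempty by ergodicity. For $A\subseteq G$, put $c_A(x,y)=-k(x^{-1}y)$ if exactly one of $x$ and $y$ lies in $A$, and $c_A(x,y)=k(x^{-1}y)$ otherwise.

\begin{lemma}\label{lem:local}
The following holds for almost every $\omega$. Let $N$ be an abelian subgroup, possibly trivial, that preserves $A=A_\omega$. Let $F\subseteq G$ be $N$-invariant with a finite set $F_0$ of orbit representatives. Then
\begin{equation}\label{eq:local}
\sum_{x\in F_0}\sum_{y\notin F}c_A(x,y)\geq0.
\end{equation}
Moreover, $N\bs W_\omega$ is taut in $N\bs X$.
\end{lemma}

\begin{proof}
First let $N=1$. If~\eqref{eq:local} fails, then there are a finite set $F$, a number $\eta>0$, and a set $B$ of finite positive measure on which the sum is less than $-\eta$. Given $r$, freeness lets us shrink $B$ so that $gB\cap B=\emptyset$ for $1\leq|g|\leq r$. Put $\cE=\bigcup_{x\in F}x^{-1}B$. If $r$ is large and $\omega\in B$, then $E_\omega$ consists of $F$ and some distant translates of $F$, and
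\[
\|\cA+\cE\|-\|\cA\|=\int_B\sum_{x\in F}\sum_{y\notin E_\omega}c_{A_\omega}(x,y)\,d\mu(\omega).
\]
As $k$ is summable, this is negative for large $r$, a contradiction.

At most $|g||\delta F|$ points $x\in F$ satisfy $xg\notin F$. So~\eqref{eq:local} gives $|\delta F|-2|W_\omega\cap\delta F|+\frac13|\delta F|\geq0$, which is tautness. For general $N\cong\Z^n$, apply both inequalities to $\Phi F_0$, where $\Phi$ is a large cube in $N$, divide by $|\Phi|$, and take the limit.
\end{proof}

\subsection{Blocks}

A \emph{block} is a set $\Omega_0\subseteq\Omega$ of positive measure, any two of whose translates are equal or disjoint. Let $H$ be its stabilizer. By ergodicity, the translates partition $\Omega$ and $H$ acts ergodically on $\Omega_0$. If $H\leq H'\leq G$, then $H'\Omega_0$ is a block with stabilizer $H'$. If an $H$-equivariant map on $\Omega_0$ has a fiber of positive measure, then that fiber is a block, and its stabilizer is the stabilizer in $H$ of the corresponding value.

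Given a block $\Omega_0$ and a cut $\cE$, define $H$-invariant functions on the vertices and edges of $X$ by
\[
f(x)=\mu\{\omega\in\Omega_0\mid x\in E_\omega\},\qquad w(e)=\mu\{\omega\in\Omega_0\mid e\in\delta E_\omega\}.
\]
We call $w(e)$ the \emph{weight} of $e$. Summing over the vertices and the edges of $H\bs X$ gives
\begin{equation}\label{eq:sums}
\sum f=\mu(\cE),\qquad \sum w=\frac12\sum_{s\in S}\mu(\cE+s\cE)<\infty.
\end{equation}

\begin{lemma}\label{lem:key}
Let $\Omega_0$ be a block with nonabelian stabilizer $H$. If a cut $\cE$ satisfies $\mu(\cE\cap\Omega_0)<\infty$, then $\mu(\cE)<\infty$.
\end{lemma}

\begin{proof}
Put $\cE_x=x\cE\cap\Omega_0$. Then $f(x)=\mu(\cE_x)$ is finite, $\cE_{hx}=h\cE_x$ for $h\in H$, and an edge $xy$ has weight $\mu(\cE_x+\cE_y)$.

We first show that $f$ tends to $0$ at infinity in $H\bs X$. Otherwise, $f\geq a>0$ at infinitely many vertices. Delete a nonempty finite set of vertices from the $1$-skeleton of $H\bs X$ so that the remaining edges have total weight less than $\kappa a/2$. Some infinite component $D$ of the remainder contains a vertex where $f\geq a$. Let $x\in G$ lie over this vertex, let $\widetilde D$ be the component of the preimage of $D$ containing $x$, and let $C\leq H$ be the stabilizer of $\widetilde D$. The group $\pi_1(D)$ is generated by loops that cross each edge at most twice. So $C$ is generated by elements $c$ with $\mu(\cE_x+c\cE_x)<\kappa a$. These commute by Lemma~\ref{lem:gap}, and so $C$ is abelian. The vertex set of $\widetilde D$ has $C$-finite coboundary but is not $C$-finite. Its complement is not $C$-finite either, since it contains a coset of $H$ and $[H:C]=\infty$. This contradicts Lemma~\ref{lem:bound}.

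Thus the vertex set $F_t=\{f>t\}$ of $H\bs X$ is finite for $t>0$. We have
\[
\int_0^\infty|\delta F_t|\,dt=\sum_{xy}|f(x)-f(y)|\leq\sum w<\infty,
\]
so $t|\delta F_t|\leq1$ for arbitrarily small $t$. Let $\cE^t$ be the union of the sets $\cE\cap x^{-1}\Omega_0$ with $Hx\in F_t$. It has finite measure. Its weights are at most $w+t$ on $\delta F_t$ and at most $w$ elsewhere. For the values of $t$ just found, Lemma~\ref{lem:gap} and~\eqref{eq:sums} give $\kappa\mu(\cE^t)\leq1+\sum w$. Now let $t$ tend to $0$.
\end{proof}

\begin{corollary}\label{cor:block}
Let $\Omega_0$ be a block with nonabelian stabilizer $H$.
\begin{enumerate}[label=(\arabic*)]
\item The center of $H$ preserves $A_\omega$ for almost every $\omega\in\Omega_0$.
\item The group $H$ does not have two commuting, nonabelian normal subgroups.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $z$ be central in $H$. The formula $T(g\omega)=gz\omega$, for $g\in G$ and $\omega\in\Omega_0$, defines a measure preserving bijection of $\Omega$ that commutes with $G$. The cut $\cA+T\cA$ agrees with $\cA+z\cA$ on $\Omega_0$, so it has finite measure by Lemma~\ref{lem:key}. Thus $T$ preserves the class of $\cA$. It also preserves cost, and so it preserves the largest minimizer. Hence $zA_\omega=A_{T\omega}=A_\omega$ on $\Omega_0$.

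(2) Suppose that $N_1$ and $N_2$ are such subgroups. Put $\cA_0=\cA\cap\Omega_0$ and $\beta(h)=\cA_0+h\cA_0$. For $a\in N_1$ and $b\in N_2$, the equation $ab=ba$ gives
\[
\beta(b)+a\beta(b)=\beta(a)+b\beta(a).
\]
The right side has measure at most $2\mu(\beta(a))$. Lemma~\ref{lem:gap}, applied to two noncommuting elements of $N_1$, shows that $\mu(\beta(b))$ is bounded on $N_2$. So $N_2$ has a bounded orbit, and hence a fixed point, in the affine Hilbert space $1_{\cA_0}+L^2(\Omega_0)$. The fixed point is unique by Lemma~\ref{lem:gap}. It is therefore $H$-invariant, and so it is a constant function. Thus $\cA_0$ or $\Omega_0-\cA_0$ has finite measure. By Lemma~\ref{lem:key}, $\cA$ is not essential, a contradiction.
\end{proof}

\section{Ends of Walls and Nesting}\label{sec:ends}

Suppose that an abelian subgroup $N$ preserves $A_\omega$. For $r\geq0$, the \emph{$r$-graph} of $N\bs W_\omega$ has the edges of $N\bs W_\omega$ as its vertices, two being adjacent if their distance in $N\bs X$ is at most $r$. Its components are the \emph{$r$-components}. Each of them is a cocycle of $N\bs X$.

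\begin{lemma}\label{lem:ends}
Let $\Omega_0$ be a block with stabilizer $H$. Let $N$ be a central subgroup of $H$ that preserves $A_\omega$ for $\omega\in\Omega_0$, and assume that $H/N$ has only finitely many elements of finite order. Then, for almost every $\omega\in\Omega_0$, every $r$-component of $N\bs W_\omega$ is one-ended. Moreover, for each $e\in W_\omega$, the set $W_\omega\cap He$ is not $N$-finite.
\end{lemma}

\begin{proof}
We first put these graphs in the setting of Fact~\ref{fact:adams}. Push the measure on $\Omega_0$ forward by $\omega\mapsto A_\omega$. The result is $\sigma$-finite by~\eqref{eq:sums} and is invariant under $H/N$. Let $\Omega_1$ be its product with the Bernoulli shift $[0,1]^{H/N}$, so that $H/N$ acts freely on $\Omega_1$. Push the maps $m_n$ of~\ref{M4} forward along an $H$-equivariant map $G\to H/N$, and average them over the fibers of $\omega\mapsto A_\omega$. Fact~\ref{fact:cfw} then shows that the orbit relation on $\Omega_1$ is hyperfinite.

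Let the edges $e_i$ represent the $H/N$-orbits of edges of $N\bs X$. The pairs $(\omega,i)$ with $\omega\in\Omega_1$ and $e_i\in N\bs W_\omega$ form a space of finite measure, by~\eqref{eq:sums}. Declare two pairs equivalent if their first coordinates lie in the same orbit. This relation is measure preserving and hyperfinite, and the map $(h^{-1}\omega,j)\mapsto he_j$ identifies the class of $(\omega,i)$ with $N\bs W_\omega$. By Fact~\ref{fact:adams}, each $r$-component has at most two ends. A finite $r$-component would bound a finite set by Lemma~\ref{lem:bound}, contradicting tautness. So all $r$-components are infinite, and the last assertion of the lemma follows from Fact~\ref{fact:mtp}.

Suppose that two-ended $r$-components occur with positive measure. We work in $N\bs X$. A \emph{half} of a two-ended component $V$ is an infinite subset with infinite complement and finite frontier in the $r$-graph. The coboundary of a half is a finite $2$-cochain, and the complementary half has the same coboundary. There are countably many possibilities for the frontier and the coboundary of a half, so some frontier $J$ and coboundary $u$ occur together with positive measure. By Fact~\ref{fact:mtp}, we can find a component $V$ with a half $V_1$ of this kind, together with infinitely many $h\in H/N$ for which $V$ has a half with frontier $hJ$ and coboundary $hu$. That half or its complement differs from $V_1$ by a finite set $v_h\subseteq V$. Thus
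\[
\delta v_h=u+hu.
\]
Any given finite connected part of $V$ misses $hJ$ for all but finitely many $h$, and then it lies in one of the two halves determined by $h$. Such a part may contain arbitrarily many edges of both $V_1$ and $V-V_1$. Hence $|v_h|\to\infty$.

One of these elements $h$ has infinite order. The preimage of $\langle h\rangle$ in $H$ is abelian, and $\sum_{i\in\Z}h^iv_h$ is a cocycle. By Lemma~\ref{lem:bound}, this cocycle equals $\sum_ih^i\delta F$ for a finite vertex set $F$. So $v_h+\delta F$ meets each $\langle h\rangle$-orbit in an even number of edges, and therefore $v_h+\delta F=m+hm$ for a finite $1$-cochain $m$. Taking coboundaries shows that the finite cochain $u+\delta m$ is $h$-invariant. Hence $u=\delta m$.

Now let $h'$ be any of our infinitely many elements. The finite cochain $v_{h'}+m+h'm$ is a cocycle, so it equals $\delta F'$ for a finite set $F'$. All but at most $2|m|$ of its edges lie in $N\bs W_\omega$. This contradicts tautness once $|v_{h'}|$ is large.
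\end{proof}

\begin{lemma}\label{lem:nest}
Let $A=A_\omega$ and $A'=A_{\omega'}$ satisfy Lemma~\ref{lem:local}, and let $W$ and $W'$ be their walls. Suppose that an abelian subgroup $N$ preserves $A$ and $A'$, and that for every $r$:
\begin{enumerate}[label=(\roman*)]
\item all $r$-components of $N\bs W$ and of $N\bs W'$ are one-ended;
\item the set of vertices within distance $r$ of both $W$ and $W'$ is $N$-finite.
\end{enumerate}
Then $A$ and $A'$ are nested. Moreover, apart from an $N$-finite set of edges, $W$ lies in one side of $W'$.
\end{lemma}

\begin{proof}
By (ii), only finitely many edges of $N\bs W$ lie in $N\bs W'$, and only finitely many adjacent pairs in the $r$-graph of $N\bs W$ lie in different sides of $W'$. By (i), each $r$-component lies in one side apart from finitely many edges. Any two $0$-components are contained in a common $r$-component for some $r$, so this side is the same for all of them. All but finitely many $0$-components miss $N\bs W'$ and thus have no exceptional edges. This proves the last assertion. The same holds with $W$ and $W'$ interchanged.

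Replacing $A$ or $A'$ by its complement does not affect~\eqref{eq:local}. So we may assume that only an $N$-finite set of edges of $W$ touch $A'$, and only an $N$-finite set of edges of $W'$ touch $A$. Then $F=A\cap A'$ has $N$-finite coboundary, and its complement is not $N$-finite. By Lemma~\ref{lem:bound}, $F$ is $N$-finite. Add the inequalities~\eqref{eq:local} for $(A,F)$ and $(A',F)$. The terms with $y\in A+A'$ cancel, leaving
\[
-2\sum_{x\in F_0}\ \sum_{y\notin A\cup A'}k(x^{-1}y)\geq0.
\]
As $k$ is positive, either $A\cap A'=\emptyset$ or $A\cup A'=G$.
\end{proof}

\section{Pairs of Walls}\label{sec:pairs}

We now use the surface to verify the hypotheses of Lemma~\ref{lem:nest}.

\begin{proposition}\label{prop:pairs}
One of the following holds.
\begin{enumerate}[label=(\alph*)]
\item There is a block $\Omega_0$ with abelian stabilizer $H$ such that, for each $g\notin H$, almost every pair in $\Omega_0\times g\Omega_0$ satisfies the hypotheses of Lemma~\ref{lem:nest} with $N=H\cap gHg^{-1}$.
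\item The sets $A_\omega$ and $A_{\omega'}$ are nested for almost every $(\omega,\omega')\in\Omega\times\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a criterion for hypothesis} (ii). Let $\Omega_0$ be a block with stabilizer $H$, let $g\in G$, and put $L=H\cap gHg^{-1}$. Let $N\leq L$ preserve $A_\omega$ for $\omega\in\Omega_0\cup g\Omega_0$. Suppose that there is an $L$-equivariant map from $\Omega_0\times g\Omega_0$ to a countable $L$-set whose point stabilizers lie in $N$. We show that (ii) holds almost everywhere on $\Omega_0\times g\Omega_0$.

Let $\Xi$ be the preimage of an $N$-orbit. An element of $G$ that carries a point of $\Xi$ into $\Xi$ lies in $L$, and hence in $N$. So the sets $x^{-1}\Xi$, for $Nx\in N\bs G$, are disjoint. Let $K$ be the set of $\omega\in\Omega$ for which $W_\omega$ comes within distance $r$ of $1$. It has finite measure. A vertex $x$ is within distance $r$ of both walls exactly when $x^{-1}(\omega,\omega')\in K\times K$. So the integral over $\Xi$ of the number of such cosets $Nx$ is
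\[
\sum_{Nx}(\mu\times\mu)\bigl(x^{-1}\Xi\cap(K\times K)\bigr)\leq\mu(K)^2<\infty.
\]
Countably many sets $\Xi$ cover $\Omega_0\times g\Omega_0$, which proves (ii).

\emph{Step 2: choice of a block.} Consider all pairs consisting of a block $\Omega_0$ and a multicurve $\sigma$ preserved by its stabilizer $H$. One such pair is $(\Omega,\emptyset)$. Choose a pair for which $\sigma$ has as many curves as possible and, subject to this, $H_Y$ is nonabelian for as few pieces $Y$ as possible.

Suppose that $H$ is abelian. Enlarge the block so that $H$ becomes a maximal abelian subgroup of $G$. Let $g\notin H$. The group $\langle H,gHg^{-1}\rangle$ is nonabelian. Otherwise, $g$ would normalize $H$, and $\langle H,g\rangle$ would be solvable and hence abelian. This nonabelian group is the stabilizer of a block containing $\Omega_0$ and of a block containing $g\Omega_0$, and $N=H\cap gHg^{-1}$ is central in it. By Corollary~\ref{cor:block}(1), $N$ preserves $A_\omega$ for $\omega\in\Omega_0\cup g\Omega_0$. Lemma~\ref{lem:ends} gives (i). Step~1, applied to a constant map, gives (ii). So (a) holds.

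From now on, $H$ is nonabelian. For each piece $Y$ of $\sigma$, the group $H$ fixes no curve of $Y$, by the maximality of $\sigma$. Compose $\Omega_0\to Q\to\PML(Y)$ with the map in~\ref{M3}. No multicurve has a preimage of positive measure, again by maximality. So we obtain an $H$-equivariant map
\[
\xi_Y\colon\Omega_0\to\partial\cC(Y).
\]
If $H_Y$ is nonabelian, then the fibers of $\xi_Y$ are null. Indeed, a fiber of positive measure would be a block whose stabilizer has cyclic image in $\Mod(Y)$ (Lemma~\ref{lem:wander}), contrary to our second choice. The translated pairs $(g\Omega_0,g\sigma)$ have the same properties.

By~\ref{M1}, there is a minimal set $I$ of pieces such that the kernel of $H\to\prod_{Y\in I}H_Y$ is abelian. It is nonempty. Suppose that $I$ is the disjoint union of two nonempty sets. The corresponding kernels $N_1$ and $N_2$ are nonabelian, and $[N_1,N_2]$ lies in the abelian normal subgroup $N_1\cap N_2$. So any $a\in N_1$ and $b\in N_2$ generate a solvable group, and hence commute. This contradicts Corollary~\ref{cor:block}(2). Therefore $I$ consists of one piece $Y$, which we now fix. Let $Z$ be the abelian kernel of $H\to H_Y$. As solvable subgroups are abelian, $H_Y$ is nonabelian and $Z$ is central in $H$. By Corollary~\ref{cor:block}(1), $Z$ preserves $A_\omega$ for $\omega\in\Omega_0$.

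\emph{Step 3: an equivariant map.} Let $g\in G$ and $L=H\cap gHg^{-1}$. We claim that there is an $L$-equivariant map from $\Omega_0\times g\Omega_0$ to a countable $L$-set whose point stabilizers lie in $Z$.

We use the following observation. Let a countable torsion-free group $\Lambda$ act on a second countable space, and suppose that the space is covered by open sets $U$ for which $\{\gamma\mid\gamma U\cap U\neq\emptyset\}$ is finite. List a countable subcover. Send a point $\xi$ to $\{\gamma\mid\xi\in\gamma U\}$, using the first $U$ for which this set is nonempty. This is an equivariant Borel map to the set of nonempty finite subsets of $\Lambda$, on which $\Lambda$ acts freely.

If some curve of $g\sigma$ cannot be isotoped off $Y$, then $L$ preserves its subsurface projection to $Y$, which is a finite set of curves. So $L$ fixes a vertex of $\cC(Y)$. By Lemma~\ref{lem:wander}, the observation applies to $L_Y$ acting on $\partial\cC(Y)$. Composing with $\xi_Y$ proves the claim.

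Otherwise, $Y$ lies in a piece $Y'$ of $g\sigma$, and we have the map $\xi'\colon g\Omega_0\to\partial\cC(Y')$ from Step~2. If $Y'\neq Y$, then a boundary curve of $Y$ is a vertex of $\cC(Y')$ fixed by $L$. Apply the observation to $L_{Y'}$ and compose with $\xi'$. The resulting stabilizers act trivially on $Y'$, and so they lie in $Z$.

Finally, let $Y'=Y$. If $(gHg^{-1})_Y$ is abelian, then it is generated by a pseudo-Anosov class, by~\ref{M1}. The observation then applies to $L_Y$ acting on the complement of the two fixed points in $\partial\cC(Y)$, and $\xi_Y$ avoids these points almost everywhere. If $(gHg^{-1})_Y$ is nonabelian, then the fibers of $\xi'$ are null. Push the measure on $\Omega_0$ forward by $\omega\mapsto(A_\omega,\xi_Y(\omega))$. The result is $\sigma$-finite by~\eqref{eq:sums}, and $Z$ acts trivially on it. So it carries a measure preserving action of $L_Y$, to which we apply Lemma~\ref{lem:rankone} with $\eta=\xi'(\omega')$. By Fubini's theorem, this assigns a nonempty finite subset of $L_Y$ to almost every $(\omega,\omega')$, equivariantly. The claim is proved.

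\emph{Step 4: conclusion.} By symmetry, the claim also holds with $gZg^{-1}$ in place of $Z$. The product of the two maps has point stabilizers in $N=Z\cap gZg^{-1}$. So Step~1 gives (ii). As $Z$ is finitely generated abelian and $H/Z$ is torsion-free, $H/N$ has finitely many elements of finite order, and likewise for $gHg^{-1}/N$. So Lemma~\ref{lem:ends} gives (i). Every pair in $\Omega\times\Omega$ has a translate in some $\Omega_0\times g\Omega_0$. Hence (b) follows from Lemma~\ref{lem:nest}.
\end{proof}

\section{Rigid Groups Have No Essential Cuts}\label{sec:rigid}

\begin{theorem}\label{thm:rigid}
If $G$ is rigid, then no $G$-space contains an essential cut.
\end{theorem}

\begin{proof}
Otherwise, let $\cA$ be a largest minimizer as in Section~\ref{sec:least}. We rule out both alternatives of Proposition~\ref{prop:pairs}.

\emph{Alternative} (a). Let $g\notin H$ and $N=H\cap gHg^{-1}$. For almost every $(\omega,\omega')\in\Omega_0\times g\Omega_0$, one side of $W_{\omega'}$ contains all of $W_\omega$ apart from an $N$-finite set. We claim that this side does not depend on $\omega$. Let $h\in H$ and $e\in W_\omega$. As $H$ is abelian, $h$ moves all edges of $He$ the same distance. By Lemma~\ref{lem:ends}, $W_\omega\cap He$ is not $N$-finite. So, by hypothesis (ii), the walls $W_\omega$ and $W_{h\omega}=hW_\omega$ select the same side. The claim follows from the ergodicity of $H$ on $\Omega_0$.

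A cocycle that meets a triangle of $X$ cuts off one vertex of that triangle from the other two. Say that a translate of $\Omega_0$ \emph{branches} at a triangle if at least two of its vertices are each cut off by a positive measure set of walls from that translate. We claim that at most one translate branches at any triangle. Suppose that distinct translates $\Omega_1$ and $\Omega_2$ both do. Then some vertex $u$ is cut off with positive measure in both. Choose generic $\omega_i\in\Omega_i$ whose walls cut off $u$, and let $U_i$ be the side of $W_{\omega_i}$ containing $u$. These two sides are nested, they intersect, and they do not cover $G$. So we may assume that $U_1\subseteq U_2$. Choose a generic $\omega_3\in\Omega_1$ whose wall cuts off another vertex $v$, and let $U_3$ be its side containing $v$. The three vertices of the triangle show that $U_2-U_3$, $U_3-U_2$, and $G-(U_2\cup U_3)$ are nonempty. So $U_2\cap U_3=\emptyset$. Now every edge of $W_{\omega_1}$ has an endpoint in $U_2$, while every edge of $W_{\omega_3}$ has an endpoint outside $U_2$. This contradicts the previous paragraph and proves the claim.

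Consequently, if $\Omega_0$ branches at both $\tau$ and $g\tau$, then $g\in H$. So $\Omega_0$ branches at only finitely many $H$-orbits of triangles. Consider the weights $w$ of the cut $\cA$. At any other triangle, two edges have equal weight and the third has weight $0$. Choose $t>0$ smaller than some weight, and smaller than every positive weight on a triangle at which $\Omega_0$ branches. The set $J=\{e\mid w(e)>t\}$ is nonempty and $H$-invariant, and it is $H$-finite by~\eqref{eq:sums}. In each triangle, $J$ contains all or none of the edges of positive weight. Hence $W_\omega\cap J$ is a cocycle for almost every $\omega\in\Omega_0$. It is taut, and it is nonempty with positive measure.

Delete $J$ from the $1$-skeleton of $X$. The quotient of the remainder by $H$ has an infinite component. Let $D$ be the vertex set of a component of its preimage, and let $C\leq H$ be the stabilizer of $D$. Then $\delta D$ is $C$-finite and $D$ is not. By Lemma~\ref{lem:bound}, $G-D$ is $C$-finite. In particular, $D$ meets each of its $H$-translates, and so $D$ is $H$-invariant. For $\omega\in\Omega_0$, let $E_\omega$ be the side of $W_\omega\cap J$ that misses $D$. Extend this family equivariantly to $\Omega$, obtaining a set $\cE$. The measure of $\{\omega\in\Omega_0\mid x\in E_\omega\}$ is at most the weight of a path from $x$ to $D$. So it is finite, and it vanishes outside finitely many cosets $Hx$. Thus $\mu(\cE)<\infty$, contradicting Lemma~\ref{lem:taut}.

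\emph{Alternative} (b). Define an invariant pseudometric on $G$ by $d(x,y)=\mu(x\cA+y\cA)$. This is the measure of the set of walls that separate $x$ from $y$. Four points can be divided into two pairs in three ways, and sets that induce two different divisions are not nested. So at most one division occurs with positive measure. It follows that $d$ satisfies the four point condition. Hence $G$ acts isometrically on an $\R$-tree $T$ spanned by the image of $G$. If orbits were bounded, then $G$ would fix a point of $1_\cA+L^2(\Omega)$. That point would be a constant function, and $\cA$ would not be essential. So the action is nontrivial.

Let a subgroup $C$ fix pointwise an arc of length $\lambda>0$ in a segment $[x,y]$, where $x,y\in G$. Put $v=1_{x\cA}-1_{y\cA}\in L^2(\Omega)$. For $c\in C$, the number
\[
\langle v,cv\rangle=\tfrac12\bigl(d(x,cy)+d(y,cx)-d(x,cx)-d(y,cy)\bigr)
\]
is the signed length of the overlap of $[x,y]$ and $[cx,cy]$, and so it is at least $\lambda$. The vector of least norm in the closed convex hull of $Cv$ is therefore nonzero. It is fixed by $C$, so $C$ is abelian by Lemma~\ref{lem:gap}. As ascending chains of abelian subgroups stabilize, the action on the minimal subtree of $T$ is stable.

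By Bestvina and Feighn~\cite[Thm.~9.5]{bf}, a finitely presented group with a nontrivial, minimal, stable action on an $\R$-tree splits over a subgroup that has an abelian quotient whose kernel fixes an arc. Here that subgroup is solvable, and hence abelian. This contradicts rigidity.
\end{proof}

Theorem~\ref{thm:rigid} and Proposition~\ref{prop:cut} together give the following.

\begin{corollary}\label{cor:rigid}
Every rigid, finitely presented subgroup of $\Gamma$ is semistable at infinity.
\end{corollary}

\section{Proof of the Main Theorem}\label{sec:main}

The mapping class group of a surface with boundary embeds in that of the surface obtained by capping each boundary component with a one-holed torus. A surface without boundary and of nonnegative Euler characteristic has mapping class group finite or isomorphic to that of the once punctured torus. So, after passing to a finite index subgroup, it suffices to treat a finitely presented subgroup $G\leq\Gamma$, with $\Gamma$ as in Section~\ref{ssec:mcg}.

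A group is \emph{slender} if all of its subgroups are finitely generated. By~\ref{M2}, the slender subgroups of $G$ are exactly the abelian ones. So they have no infinite dihedral quotients, and they satisfy the ascending chain condition. Under these hypotheses, Louder and Touikan~\cite[Cor.~2.6]{lt} prove that the process of repeatedly passing to the vertex groups of a slender JSJ decomposition terminates. Every group in the resulting finite hierarchy is finitely presented, since all edge groups are. A terminal group $G'$ is slender or has trivial JSJ decomposition. By the description of the vertex groups of such decompositions (\cite{fp}; see also~\cite[Ch.~6]{gl}), one of the following holds.
\begin{enumerate}[label=(\arabic*)]
\item The group $G'$ is abelian.
\item The group $G'$ has an abelian normal subgroup with quotient a hyperbolic $2$-orbifold group.
\item The group $G'$ does not split over an abelian subgroup.
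\end{enumerate}

Finitely generated abelian groups are semistable at infinity. In case (2), either the normal subgroup is trivial and $G'$ is a free or surface group, or it is infinite, finitely generated, and of infinite index, and Mihalik's theorem~\cite{mihalik83} applies. Either way, $G'$ is semistable at infinity.

For case (3), recall the algebraic torus theorem of Dunwoody and Swenson~\cite{ds}. It states that if a finitely generated group has more than one end relative to a virtually polycyclic subgroup, then it is virtually polycyclic, or it has a nonelementary Fuchsian quotient with virtually polycyclic kernel, or it splits over a virtually polycyclic subgroup. Virtually polycyclic subgroups of $\Gamma$ are abelian. So a group of type (3) that is not of type (1) or (2) is rigid, and Corollary~\ref{cor:rigid} applies to it.

Thus every terminal group is semistable at infinity. By Mihalik and Tschantz~\cite{mt}, the fundamental group of a finite graph of groups is semistable at infinity if its vertex groups are finitely presented and semistable at infinity and its edge groups are finitely generated. Induction up the hierarchy shows that $G$ is semistable at infinity. This proves the Main Theorem. \qed

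\begin{proof}[Proof of Corollary~\ref{cor:intro}]
The group $G$ is semistable at infinity by the Main Theorem. Part (1) follows from Geoghegan and Mihalik~\cite{gm}. In part (2), the ends of $M$ and $M'$ are Mittag-Leffler, so the uniqueness theorem of Calcut and Gompf~\cite{cg} applies.
\end{proof}

\appendix

\section{Measure Preserving Actions}\label{app}

We recall three classical facts and then prove the two lemmas on acylindrical actions that were used in Section~\ref{sec:pairs}.

\subsection{Classical Results}

Equivalence relations here are measurable and have countable classes. Such a relation is \emph{hyperfinite} if it is an increasing union of subrelations with finite classes. This property passes to restrictions, and to the product with the full relation on a countable set.

\begin{fact}[Connes, Feldman, and Weiss~\cite{cfw}]\label{fact:cfw}
Let a countable group $\Lambda$ act on a measure space $\Omega$, preserving the measure. Suppose that there are maps $m_n\colon\Omega\to\Prob(\Lambda)$ such that $\|m_n(g\omega)-gm_n(\omega)\|_1\to0$ for each $g$ and almost every $\omega$. Then the orbit relation is hyperfinite.
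\end{fact}

\begin{fact}[Mass transport]\label{fact:mtp}
For a measure preserving relation $\sim$ and a function $\phi\geq0$ on equivalent pairs,
\[
\int\sum_{\omega'\sim\omega}\phi(\omega,\omega')\,d\mu(\omega)=\int\sum_{\omega'\sim\omega}\phi(\omega',\omega)\,d\mu(\omega).
\]
In particular, if $\mu$ is finite, then a measurable set meets almost every infinite component of a measurable subgraph of the relation in an empty or infinite set. (Otherwise, let each point of the component divide a unit of mass among the finitely many points of the set.)
\end{fact}

\begin{fact}[Adams~\cite{adams}]\label{fact:adams}
For a hyperfinite, measure preserving relation on a finite measure space, almost every component of a bounded degree measurable subgraph has at most two ends.
\end{fact}

\subsection{Acylindrical Actions}

Let $\cC=\cC(Y)$ be a curve graph and let $\Lambda\leq\Mod(Y)$ be torsion-free. Choose $D\geq1$ so that all geodesic triangles with vertices in $\cC\cup\partial\cC$ are $D$-slim.

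\begin{lemma}\label{lem:wander}
Let $o$ be a vertex of $\cC$ and let $r\geq0$. Each $p\in\partial\cC$ has a neighborhood $U$ such that only finitely many $\gamma\in\Lambda$ satisfy both $d(o,\gamma o)\leq r$ and $\gamma U\cap U\neq\emptyset$. Moreover, the stabilizer of $p$ in $\Lambda$ is cyclic.
\end{lemma}

\begin{proof}
Take $o'$ far along a ray from $o$ to $p$. Take $U$ so small that every ray from $o$ to a point of $U$ passes within $D$ of $o'$. An element $\gamma$ as in the statement moves both $o$ and $o'$ by at most $r+10D$. If $o'$ is far enough from $o$, acylindricity allows only finitely many such elements. By Osin~\cite[Thm.~1.1]{osin}, the stabilizer of $p$ is virtually cyclic or has bounded orbits. In the second case it is finite, by what we just proved. As $\Lambda$ is torsion-free, the stabilizer is cyclic.
\end{proof}

\begin{lemma}\label{lem:rankone}
Let $\Lambda$ act on a measure space $(\Omega_1,\mu)$, preserving the measure, and let $\xi\colon\Omega_1\to\partial\cC$ be equivariant. Then there is an equivariant map assigning a finite subset of $\Lambda$ to each $(\omega,\eta)\in\Omega_1\times\partial\cC$ such that, for almost every $\omega$, this subset is nonempty for all but countably many $\eta$.
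\end{lemma}

\begin{proof}
Let $p\neq q$ be points of $\partial\cC$, and let $o$ be a vertex on a geodesic joining them. Choose disjoint neighborhoods $U$ of $p$ and $V$ of $q$ such that every geodesic from $V$ to $U$ passes within $3D$ of $o$, and such that $U$ satisfies Lemma~\ref{lem:wander} with $r=500D$. Let $K\subseteq\xi^{-1}(U)$ have finite measure. Countably many such boxes $K\times V$ cover the pairs with $\eta\neq\xi(\omega)$. Fix one box.

Put $K_\omega=\{\gamma\mid\gamma^{-1}\omega\in K\}$. For $\gamma,\gamma'\in K_\omega$, say that $\gamma'$ is \emph{ahead} of $\gamma$ if $d(\gamma o,\gamma'o)\geq100D$ and some geodesic ray from $\gamma o$ to $\xi(\omega)$ passes within $4D$ of $\gamma'o$. If there are such elements $\gamma'$, then the \emph{parent} of $\gamma$ is one that minimizes $d(\gamma o,\gamma'o)$. Ties are broken by the position of $\gamma^{-1}\gamma'$ in a fixed enumeration of $\Lambda$. This construction is equivariant. A \emph{line of descent} is an infinite sequence in which each term is the parent of the next.

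Let $K'$ be the set of $\omega\in K$ for which $1$ begins a line of descent. It is analytic, and hence measurable. For $\omega\in K'$, let $n(\omega)\geq1$ be the number of children of $1$ that begin lines of descent. Each element has at most one parent, so the invariance of $\mu$ gives $\int_{K'}n\,d\mu\leq\mu(K')<\infty$. Thus $n=1$ almost everywhere. Therefore, for almost every $\omega$, each element of $K_\omega$ begins at most one line of descent. Fix such an $\omega$. Only countably many points of $\partial\cC$ are limits of sequences $\gamma_no$ for which $(\gamma_n)$ is a line of descent.

Let $\eta$ be any other point for which $R=\{\gamma\in K_\omega\mid\gamma^{-1}\eta\in V\}$ is nonempty. Let $\ell$ be a geodesic from $\eta$ to $\xi(\omega)$. The set $Ro$ lies within $3D$ of $\ell$. If $\gamma\in K_\omega$ and $\gamma o$ is within $5D$ of $\ell$, define the \emph{position} of $\gamma$ to be the parameter of a nearest point of $\ell$. By the choice of $U$, each bounded interval contains the positions of only finitely many elements. By slimness, an element $\gamma$ with a position has two further properties.
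\begin{enumerate}[label=(\arabic*)]
\item Every element ahead of $\gamma$ has a position, which exceeds that of $\gamma$ by at least $80D$.
\item Every element of $R$ whose position exceeds that of $\gamma$ by at least $200D$ is ahead of $\gamma$.
\end{enumerate}

We claim that the positions of the elements of $R$ are bounded below. Otherwise, choose $\gamma_j\in R$ with positions $t_j$ satisfying $t_{j+1}\leq t_j-1000D$. Let $I_j$ be the finite set of elements with position within $200D$ of $t_j$. By (1) and (2), an element with position less than $t_j-200D$ has a parent with larger position. As the parent is a nearest element ahead, its position is at most $t_j+20D$. So the successive parents of $\gamma_n$ visit $I_{n-1},\ldots,I_1$ in turn. A diagonal argument gives elements $\beta_j\in I_j$ such that $\beta_j$ is an iterated parent of $\beta_{j+1}$ for every $j$. These lie on a line of descent that converges to $\eta$. This contradicts the choice of $\eta$ and proves the claim.

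By the claim, (1), and (2), the set $R_0$ of elements of $R$ that are not ahead of any element of $R$ is finite and nonempty. Its definition is measurable and equivariant in $(\omega,\eta)$. Assign to $(\omega,\eta)$ the set $R_0$ of the first box for which it is finite and nonempty, and assign the empty set if there is no such box.
\end{proof}

\end{document}
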